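# Submodular Tree Cover and Group Steiner Tree without Tree Embeddings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time $O(\log^{1+\epsilon}n\log F)$-approximation for Submodular Tree Cover, where $F$ is the maximum function value. This removes a logarithmic factor from the bound of Călinescu–Zelikovsky and Hajiaghayi–Khandekar–Kortsarz–Nutov. For Group Steiner Tree with $k$ groups we also remove the $\epsilon$, obtaining a randomized polynomial-time $O(\log^2k)$-approximation on general graphs.

## 1. Introduction

In **Submodular Tree Cover** (also called Polymatroid Steiner Tree) we are given an undirected $n$-vertex graph with nonnegative edge costs. We also have a value oracle for a monotone submodular $f:2^V\to\mathbb Z_{\ge0}$ with $f(\emptyset)=0$. The goal is a cheapest tree whose vertex set has value $F=f(V)$. We assume $F\ge2$, since the other cases are trivial.

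**Covering Steiner Tree** is the case $f(S)=\sum_{i=1}^k\min(d_i,|S\cap g_i|)$, for groups $g_i\subseteq V$ and demands $1\le d_i\le|g_i|$. **Group Steiner Tree** is the case in which all $d_i=1$.

### Previous results

*Polynomial time.* Hajiaghayi, Khandekar, Kortsarz and Nutov [1] obtain ratio $O(\log^{2+\epsilon}n\log F)$ for Submodular Tree Cover and apply it to their Connected Cap-SNDP problem. Călinescu and Zelikovsky [2] had obtained this bound earlier. Both build on [3], and it is still the bound quoted in 2026 [4].

For Group Steiner Tree, Garg, Konjevod and Ravi [5] obtain $O(\log n\log k)$ on trees. Tree embeddings [6] then give $O(\log^2n\log k)$ on general graphs. Gupta and Srinivasan [7] obtain the same ratio for Covering Steiner Tree. Avoiding the embedding loss in polynomial time has been a long-standing question, with progress for small aspect ratio [8] and bounded treewidth [9].

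A $\rho$-approximation for directed submodular orienteering gives ratio $O(\rho\log F)$ for tree cover. Rohwedder and Zenklusen [10] obtain $\rho=O(n^\epsilon)$ in polynomial time. A later preprint [11] also treats orienteering; I have seen only an excerpt of it and cannot compare with its guarantee.

*Quasi-polynomial time.* The algorithm of Chekuri and Pál [12] gives ratio $O(\log n\log F)$ in time $n^{O(\log n)}$. Ghuge and Nagarajan [13] obtain $O(\log^2F/\log\log F)$ in time $n^{O(\log^{1+\epsilon}F)}$.

*Hardness.* Unless NP has quasi-polynomial Las Vegas algorithms, Group Steiner Tree has no $O(\log^{2-\epsilon}k)$-approximation [14], and Connected Cap-SNDP has no $O(\log^{2-\epsilon}n)$-approximation [1]. Under stronger assumptions the first bound becomes $\Omega(\log^2k/\log\log k)$ [15].

### New results

Logarithms are base 2, and $\kappa=\max\{4,\min\{n,F\}\}$. Running times omit a factor polynomial in the input length. Both theorems hold with or without a prescribed root.

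**Theorem 1.** For every $0<\epsilon\le1$, Submodular Tree Cover has deterministic combinatorial algorithms with the following guarantees.

| | Ratio | Time |
|---|---|---|
| (a) | $O(\log^{1+\epsilon}\kappa\,\log F)$ | $n^{O(1/\epsilon)}$ |
| (b) | $O(\log\kappa\,\log F)$ | $n^{O(\log\log\kappa)}$ |
| (c) | $O(\log\kappa\,\log F/(\epsilon\log\log\kappa))$ | $n^{O(\epsilon^{-1}\log^\epsilon\kappa)}$ |

Connected Cap-SNDP with requirements $r_i$ is a rooted instance with $F=\sum r_i$ [1, §1.3]. Its ratio therefore improves to $O(\log^{1+\epsilon}n\log\sum r_i)$. For polynomially bounded $F$, the ratio for both problems drops from $\log^{3+\epsilon}n$ to $\log^{2+\epsilon}n$. The exponent 2 is optimal by the hardness results above.

**Theorem 2.** Group Steiner Tree on general graphs has a randomized polynomial-time $O(\log^2k)$-approximation. More generally, Covering Steiner Tree has a randomized polynomial-time $O(\log^2F)$-approximation, where $F=\sum d_i$.

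For Group Steiner Tree this is within $O(\log\log k)$ of the lower bound of [15]. The exponent of the running time is a very large absolute constant. Whether the $\epsilon$ in Theorem 1(a) can be removed for all submodular functions is left open.

### Credit for ideas

Section 3 uses the recursive greedy inequality of [12], in a left-to-right dynamic program like the one in [10]. It also uses portals as in Arora [16] and telescoping ball volumes as in [6]. Section 4 uses a second-moment objective, in the spirit of [5] and of $\ell_2$-shortest paths [17], and an averaging step of Frank–Wolfe type. The proofs are self-contained, and the two sections have independent notation.

## 2. Reduction to one short walk

By trying all roots, we may assume that the tree must contain a given vertex $r$. By restricting to the component of $r$, we may assume that the graph is connected. Let $d$ be the shortest-path distance and $B(x,\rho)$ the closed ball. Write $f_X(S)=f(X\cup S)-f(X)$. The function $f_X$ is monotone and submodular, hence subadditive. We apply it to walks and sequences through their vertex sets.

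**Lemma 3.** Suppose a procedure takes $L>0$ and $X$ with $f(X)<F$. It either fails or returns a walk $Q$ from $r$, of length at most $2L$, with $f_X(Q)\ge(F-f(X))/\gamma$. Suppose it does not fail when $L\ge2\,\mathrm{OPT}$. Then $O(n\log n)$ calls give an $8(1+\gamma\ln F)$-approximation.

*Proof.* Let $\Delta$ be the least radius with $f(B(r,\Delta))=F$. Then $\Delta\le\mathrm{OPT}\le n\Delta$, and the case $\Delta=0$ is trivial. Try $L=2^j\Delta$ for $1\le j\le\lceil\log n\rceil+1$.

For each $L$, start with $X=\{r\}$ and add returned walks until the procedure fails or $f(X)=F$. Each walk adds a new vertex. Some $L$ lies in $[2\,\mathrm{OPT},4\,\mathrm{OPT}]$. For this $L$, the integer $F-f(X)$ is at most $Fe^{-i/\gamma}$ after $i$ walks, so at most $1+\gamma\ln F$ walks are used. Return a spanning tree of the cheapest feasible union. ∎

## 3. Proof of Theorem 1

Fix integers $b\ge2$ and $h\ge1$. In §§3.1–3.3, $(V,d)$ is a metric on at most $n$ points, where $n\geq2$. Its diameter is at most $4b^h$, and distinct points are at distance at least 1. For a sequence of points, $\operatorname{len}$ denotes the sum of consecutive distances. Put
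$$q=1+\lceil\log_b(128h)\rceil,\qquad \tau=\lceil n^{(q+1)/h}\rceil\ge2 .$$

We build a recursion tree in which a node has many portals only if a potential drops correspondingly at all its children.

### 3.1 Regions

A *region* is a pair $(U,i)$ with $\emptyset\ne U\subseteq V$, $0\le i\le h$ and $\operatorname{diam}U\le4b^i$. For every integer $j$ define
$$m_j(U)=\max_{x\in U}|U\cap B(x,4b^j)|,\qquad \Phi(U,i)=\tau^i\prod_{j=i-q}^{i}m_j(U).$$
The quantity $m_j(U)$ is nondecreasing in $j$ and in $U$, and $m_i(U)=|U|$.

The root region is $(V,h)$, and regions with $i=0$ are leaves. For $i\ge1$ put
$$\rho=4b^{i-q},\qquad m=m_{i-q}(U),\qquad\theta=\tau|U|/m\ge\tau .$$
Call $x\in U$ *dense* if $|U\cap B(x,\rho)|\ge m/\theta$, and *sparse* otherwise. The *portal set* $Z$ is a maximal set of dense points at pairwise distances greater than $2\rho$. It is nonempty, and every dense point is within $2\rho$ of it. The children of $(U,i)$ are:

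- the *ball child* $(U\cap B(z,2b^{i-1}),\,i-1)$, for each $z\in Z$;
- the *sparse child* $(U_0,i)$, where $U_0$ is the set of sparse points, if this set is nonempty.

**Lemma 4.** We have $|Z|\le\theta^2/2$, and every child has potential at most $\Phi(U,i)/\theta$. The root has potential at most $\tau^{2h}\le4^hn^{2q+2}$ and height at most $2h$.

*Proof.* The sets $U\cap B(z,\rho)$ for $z\in Z$ are disjoint. Hence $|Z|\le\theta|U|/m=\theta^2/\tau$.

For the sparse child, $m_{i-q}(U_0)<m/\theta$, and no other factor of $\Phi$ increases. A ball child has potential at most
$$\tau^{i-1}\prod_{j=i-q-1}^{i-1}m_j(U)=\Phi(U,i)\,\frac{m_{i-q-1}(U)}{\tau|U|}\le\frac{\Phi(U,i)}\theta .$$
Finally, $\Phi(V,h)\le\tau^hn^{q+1}\le\tau^{2h}$. Potentials are at least 1 and fall by a factor of at least $\tau$ at each step. ∎

### 3.2 Splitting at portals

A *target* of $(U,i)$ is a nonempty sequence of distinct points of $U$ of length less than $b^i$. A target of a leaf is a single point.

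**Lemma 5.** Let $P$ be a target of $(U,i)$ with $i\ge1$, and let $s,t\in V$. Then $P$ is a concatenation $P_1\cdots P_p$ of $p\le2b+1$ targets of children. Moreover, there are $z_1,\dots,z_{p-1}\in Z$ such that, with $z_0=s$ and $z_p=t$,
$$\sum_{j=1}^p\operatorname{len}(z_{j-1},P_j,z_j)\le\operatorname{len}(s,P,t)+\frac{\operatorname{len}(P)}{2h}.$$

*Proof.* A piece of $P$ with only sparse points is a target of the sparse child. A piece of length less than $b^{i-1}$ containing a dense point is a target of a ball child, because $2\rho\le b^{i-1}$. So if $\operatorname{len}(P)<b^{i-1}$, we take $p=1$.

Otherwise, scan $P$ from the left. If the next point is sparse, cut off the maximal run of sparse points. If it is dense, cut off the longest piece that ends at a dense point and has length less than $b^{i-1}$.

Let $a$ be the number of pieces of the second kind. Their starting points are at least $b^{i-1}$ apart along $P$. Thus $(a-1)b^{i-1}\le\operatorname{len}(P)<b^i$, which gives $a\le b$ and $a\le2\operatorname{len}(P)/b^{i-1}$.

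No two sparse runs are adjacent. So there are at most $2a$ cuts, each next to a dense point. At each cut, insert a portal within $2\rho$ of that point, at extra length at most $4\rho$. The total increase is at most
$$8a\rho\le64b^{1-q}\operatorname{len}(P)\le\operatorname{len}(P)/(2h).\qquad∎$$

### 3.3 Recursive greedy

Fix $\lambda>0$. The procedure $\mathrm{Solve}(R,s,t,X)$ returns a sequence of points. At a leaf $R=(U,0)$ it returns a point $u\in U$ maximizing $f_X(u)-\lambda\operatorname{len}(s,u,t)$. At a region $R$ of height $H\ge1$ we consider two versions.

**Version A.** Let $a=1+2b(H-1)$ and
$$\operatorname{score}_j(A,z)=(a+j-1)f_X(A)-\lambda\operatorname{len}(s,A,z).$$
For $j=1,\dots,2b+1$ and $z\in Z\cup\{t\}$, let $A_j[z]$ maximize $\operatorname{score}_j(\cdot,z)$ among the following sequences, where $R'$ ranges over the children of $R$:

- for $j=1$, the sequences $\mathrm{Solve}(R',s,z,X)$;
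- for $j>1$ and $y\in Z$, the sequence $A_{j-1}[y]$ followed by $\mathrm{Solve}(R',y,z,X\cup A_{j-1}[y])$.

Return the sequence $A_j[t]$ with the largest value of $\operatorname{score}_{2b+1}(\cdot,t)$.

**Version B.** Try all $p\le2b+1$, all portals $z_1,\dots,z_{p-1}$ and all children $R_1,\dots,R_p$. With $z_0=s$ and $z_p=t$, compute
$$W_j=\mathrm{Solve}(R_j,z_{j-1},z_j,X\cup W_1\cup\dots\cup W_{j-1}).$$
Return the concatenation $W=W_1\cdots W_p$ maximizing $(H+1)f_X(W)-\lambda\operatorname{len}(s,W,t)$.

**Lemma 6.** Let $R$ have height $H$. Put $\alpha_H=1+2bH$ in Version A and $\alpha_H=1+H$ in Version B. For every target $P$ of $R$, the output $W$ satisfies
$$\alpha_Hf_X(W)-\lambda\operatorname{len}(s,W,t)\ \ge\ f_X(P)-\lambda\Big(\operatorname{len}(s,P,t)+\frac H{2h}\operatorname{len}(P)\Big).$$
At the root, Version A takes time $(b^hn^q)^{O(1)}$ and Version B takes time $(b^hn^q)^{O(b)}$.

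*Proof.* We use induction on $H$. Leaves are immediate. The inequality weakens as $H$ grows, so it holds for every child with $H-1$ in place of the child's height. Split $P$ by Lemma 5 and put
$$c_j=\operatorname{len}(z_{j-1},P_j,z_j)+\tfrac{H-1}{2h}\operatorname{len}(P_j).$$
Then $\sum_jc_j\le\operatorname{len}(s,P,t)+\frac H{2h}\operatorname{len}(P)$.

*Version A.* We claim that
$$\operatorname{score}_j(A_j[z_j],z_j)\ge\sum_{l\le j}\big(f_X(P_l)-\lambda c_l\big).$$
For $j=1$ this is the induction hypothesis. For $j>1$, let $A=A_{j-1}[z_{j-1}]$. Let $W'$ be the result of the call from $z_{j-1}$ to $z_j$ on a child with target $P_j$. By induction and monotonicity,
$$a f_{X\cup A}(W')-\lambda\operatorname{len}(z_{j-1},W',z_j)\ge f_{X\cup A}(P_j)-\lambda c_j\ge f_X(P_j)-f_X(A)-\lambda c_j .$$
We have $f_X(AW')=f_X(A)+f_{X\cup A}(W')$. Together with the triangle inequality, this gives
$$\operatorname{score}_j(AW',z_j)\ge\operatorname{score}_{j-1}(A,z_{j-1})+f_X(A)+af_{X\cup A}(W')-\lambda\operatorname{len}(z_{j-1},W',z_j).$$
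These two inequalities prove the claim. Now take $j=p$ and use subadditivity and $\operatorname{score}_{2b+1}\ge\operatorname{score}_p$.

*Version B.* Let $W$ be the candidate for the correct portals and children. Summing the induction hypotheses and using submodularity gives
$$Hf_X(W)-\lambda\operatorname{len}(s,W,t)\ge\sum_j\big(f_{X\cup W}(P_j)-\lambda c_j\big)\ge f_X(P)-f_X(W)-\lambda\sum_jc_j .$$
This is the required inequality.

*Time.* Put $\bar b=2b+1$. By Lemma 4, a call of Version A makes at most $\bar b|Z|(|Z|+1)^2\le\bar b\,\theta^6/2$ direct calls, each on a region of potential at most $\Phi(R)/\theta$. By induction, the total number of calls is at most $\bar b^H\Phi(R)^6$. For Version B the corresponding bounds are $\bar b^2\theta^{4\bar b}/2$ and $\bar b^{2H}\Phi(R)^{4\bar b}$. Sequences have at most $\bar b^H$ entries. The bounds on $H$ and $\Phi$ in Lemma 4 finish the proof. ∎

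### 3.4 Completing the proof

We construct the procedure of Lemma 3, for $2\le b\le\kappa$. Here $d$ is again the graph distance. On $B(r,L/2)$ use the metric $d'(x,y)=1+\kappa d(x,y)/L$ for $x\ne y$. Its diameter is at most $\kappa+1$. Put
$$h=\lceil\log_b2\kappa\rceil,\qquad\lambda=\frac{F-f(X)}{6\kappa},\qquad\alpha=\alpha_{2h}.$$
Run Solve on the root region with $s=t=r$.

Suppose $L\ge2\,\mathrm{OPT}$. Take an inclusion-minimal set of vertices of the optimal tree with value $F$. By submodularity, each of its elements has marginal value at least 1 in any order, so it has at most $\kappa$ elements. Order it along an Euler tour of the tree to obtain $P$.

Then $\operatorname{len}_{d'}(P)<2\kappa$ and $\operatorname{len}_{d'}(r,P,r)\le3\kappa$. So $P$ is a target of the root region, with $f_X(P)=6\kappa\lambda$. Lemma 6 gives
$$\alpha f_X(W)\ge\lambda\big(\kappa+\operatorname{len}_{d'}(W)\big)\ge\kappa\lambda\big(1+\operatorname{len}_d(W)/L\big).$$
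Cut $W$ into at most $1+\operatorname{len}_d(W)/L$ pieces of $d$-length at most $L$. By subadditivity, some piece has $f_X$-value at least $\kappa\lambda/\alpha=(F-f(X))/(6\alpha)$. Joining it to $r$ costs at most $L/2$. Thus Lemma 3 applies with $\gamma=6\alpha$.

We have $h=O(\log_b\kappa)$, $b^h\le2\kappa^2$ and $q=O(1+\log\log\kappa/\log b)$. Version A with $b=\lceil\log^\epsilon\kappa\rceil$ gives (a), and with $b=2$ it gives (b). Version B with $b=\lceil\log^\epsilon\kappa\rceil$ gives (c). ∎

## 4. Proof of Theorem 2

### 4.1 Reduction to a path with few collisions

All norms are Euclidean.

**Proposition 7.** Let $K\ge8$ be a power of 8. Consider a directed multigraph with layers $V_0,\dots,V_K$ and arcs from each layer to the next. Each arc carries a nonnegative rational vector of norm at most 1. Suppose some unknown path $v_0,\dots,v_K$ has arc vectors $c_1,\dots,c_K$ satisfying
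$$\|c_{a+1}+\dots+c_b\|^2\le b-a\quad\text{for all }a<b. \tag{1}$$
Then a polynomial-time algorithm finds, with probability at least $1/4$, a path from $V_0$ to $V_K$ and at least $K/2$ of its arcs whose vector sum has squared norm $O(K\log K)$.

*Proof of Theorem 2 from Proposition 7.* We construct the procedure of Lemma 3. The residual demands $d_i'=\max(0,d_i-|X\cap g_i|)$ sum to $F'=F-f(X)$.

A *token* is a triple $(v,i,j)$ with $v\in g_i\setminus X$ and $1\le j\le d_i'$. Its vector has entry $1/2$ in two coordinates, named $(v,i)$ and $(i,j)$, and is zero elsewhere. The vertices of $m$ pairwise orthogonal tokens have $f_X$-value at least $m$. The optimal tree contains $F'$ pairwise orthogonal tokens.

If $F'<8$, walk to the nearest token. Otherwise let $K$ be the largest power of 8 not exceeding $F'$. Set $V_0=\{(r,0)\}$, and let each other layer be $V\times\{0,\dots,2K\}$. For each token at $v$, include an arc with its vector from $(u,s)$ to $(v,s+\lceil Kd(u,v)/L\rceil)$ in the next layer, whenever that vertex exists.

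Every path from $V_0$ describes a walk from $r$ of length at most $2L$. If $L\ge2\,\mathrm{OPT}$, then $K$ orthogonal tokens of the optimum, in Euler-tour order, give a path satisfying (1).

Proposition 7 returns $M\ge K/2$ tokens whose sum $x$ has $\|x\|^2=O(K\log K)$. At most $4\|x\|^2$ ordered pairs of them are non-orthogonal, counting the diagonal. By Turán's theorem, at least $M^2/(4\|x\|^2)=\Omega(F'/\log F)$ of them are pairwise orthogonal. The gain can be checked, so repetition makes the failure probability negligible. Lemma 3 now applies with $\gamma=O(\log F)$. ∎

The rest of the paper proves Proposition 7. Call $v_0,\dots,v_K$ the *reference path*. We reroute it through randomly sampled vertices, using recursively computed solutions as detours. If many vertices allow a cheap detour, few samples suffice. If few do, this reveals information about the reference path, which improves the sampling deeper in the recursion.

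Let $N\ge K$ be an upper bound on the layer sizes. Fix
$$\beta=8^{13},\quad T=192\beta,\quad C=\beta^4,\quad\lambda=\frac{\log K}{\lceil\log N\rceil}\le1,\quad U=8C\lceil\log N\rceil,\quad\alpha=\lambda U=8C\log K .$$

### 4.2 Plans, cells and chains

A *route* is a path in which some arcs are marked as skipped. Its *load* is the sum of the vectors of its other arcs. A *plan* is a distribution over routes with the same two endpoints. Its *mean* $x$ is its expected load, and its *overhead* is
$$\sigma=\mathbb E\|\text{load}-x\|^2+\alpha\,\mathbb E[\text{number of skipped arcs}].$$
If its routes have $\ell$ arcs, its *penalty* is $\|x\|^4/\ell$. For a price vector $p\ge0$ define
$$\operatorname{cost}_p=\langle p,x\rangle+\sigma+\|x\|^4/\ell .$$

We concatenate plans by sampling them independently, so means and overheads add. The uniform mixture of $T$ plans with means $X_l$ and overheads $\sigma_l$ has overhead at most $\frac1T\sum_l(\sigma_l+\|X_l\|^2)$.

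For an interval $I=[a,b]$, write $|I|=b-a$. Sums over $t\in I$ range over the integers $a<t\le b$, and $c(I)=\sum_{t\in I}c_t$.

A *cell* is an interval $[j8^i,(j+1)8^i]\subseteq[0,K]$ with integers $i,j\geq0$. Its *weight* is $\omega(I)=|I|^{1/3}=2^i$. Every integer subinterval of a cell $I$ can be partitioned into cells of total weight at most $14\omega(I)$. Indeed, a proper subinterval has at most 14 maximal cells of each size smaller than $|I|$.

A *chain* is a sequence of vertices in increasing layers, in which each consecutive pair, called a *step*, spans a cell. Its weight is the sum of the weights of these cells. Suppose steps of total weight $w$ are given plans with total mean $x$ and total penalty $\Pi$. The triangle and Hölder inequalities give
$$\|x\|^4\le w^3\,\Pi. \tag{2}$$

A cell $I$ with $|I|\ge\beta$ splits into $\beta$ equal cells $J_1,\dots,J_\beta$, its *blocks*. Its *core* is the set of integers $t$ with
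$$a+3|I|/\beta<t\le b-3|I|/\beta .$$
The core has at least $|I|/2$ elements. Smaller cells have empty core.

### 4.3 Hubs and priors

A *table* $D$ on a cell $I=[a,b]$ assigns a cost in $[0,\infty]$ to every possible step within $I$. The cost of a chain is the sum over its steps. Real numbers $(e_t)_{t\in I}$ are an *allowance* for $D$ if
$$D(v_{a'},v_{b'})\le e(J):=\sum_{t\in J}e_t\qquad\text{for every cell }J=[a',b']\subseteq I .$$

Given an allowance, a *hub* of $I$ is a vertex on some chain from $v_a$ to $v_b$ of weight at most $60\omega(I)$ and cost at most $e(I)$. We call that chain a *witness*. Every $v_t$ with $a\le t\le b$ is a hub: partition $[a,t]$ and $[t,b]$ into cells. Allowances and hubs appear only in the analysis.

A *prior* $\pi$ consists of a strictly positive probability distribution $\pi_t$ on each layer. Put
$$\Lambda_t=\log\frac1{\pi_t(v_t)},\qquad G(I,D,\pi)=\sum_{t\in\operatorname{core}(I)}\log\frac1{\pi_t(\text{hubs of }I\text{ in }V_t)}.$$
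Then
$$0\le G(I,D,\pi)\le\sum_{t\in\operatorname{core}(I)}\Lambda_t. \tag{3}$$

To *sample from $I$* is to pick $t$ uniformly from its core and then a vertex from $\pi_t$. By the AM–GM inequality,
$$\Pr[\text{the sample is a hub of }I]\ge2^{-2G(I,D,\pi)/|I|}. \tag{4}$$

Given vertices $y$ in block $J_3$ and $y'$ in block $J_{\beta-2}$, define a new prior $\pi'=\mathrm{Update}(I,D,\pi,y,y')$ as follows. Outside the core of $I$, let $\pi'_t=\pi_t$. For $t$ in the core and $v\in V_t$, let $\operatorname{key}(v)$ be the least cost of a chain from $y$ through $v$ to $y'$ of weight at most $30\omega(I)$, or $\infty$ if there is none. Set
$$m(v)=\pi_t\{w:\operatorname{key}(w)\le\operatorname{key}(v)\},\qquad\pi_t'(v)\propto\pi_t(v)\,\lceil m(v)^{-1/2}\rceil .$$

**Lemma 8.** Suppose $y$ is a hub of $J_3$ and $y'$ is a hub of $J_{\beta-2}$. Then $\Lambda'_t=\log(1/\pi'_t(v_t))$ satisfies
$$\sum_{t\in I}\Lambda_t'\le\sum_{t\in I}\Lambda_t+2|I|-\tfrac12G(I,D,\pi).$$

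*Proof.* Split the two witnesses at $y$ and $y'$, as $Y_1Y_2$ and $Y_3Y_4$. Each witness has weight at most $60\cdot2^{-13}\omega(I)\le\omega(I)$. Fix $t$ in the core.

Follow $Y_2$, then the reference path through $v_t$, then $Y_3$. This gives a chain of weight at most $(1+14+14+1)\omega(I)$. Hence
$$\operatorname{key}(v_t)\le D(Y_2)+e(J_4\cup\dots\cup J_{\beta-3})+D(Y_3).$$

Now suppose $v\in V_t$ has $\operatorname{key}(v)\le\operatorname{key}(v_t)$. Extend the chain defining $\operatorname{key}(v)$ by $Y_1$ and $Y_4$, and then along the reference path to $v_a$ and $v_b$. The result has weight at most $(30+2+28)\omega(I)$ and cost at most $e(I)$. So $v$ is a hub of $I$. It follows that $m(v_t)\le\pi_t(\text{hubs of }I\text{ in }V_t)$.

Ordering the layer by key shows that the normalizing constant of $\pi_t'$ is at most $1+\int_0^1s^{-1/2}ds=3$. Thus $\Lambda'_t\le\Lambda_t+2-\frac12\log(1/m(v_t))$. Sum over the core. ∎

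### 4.4 The algorithm

The procedure $\mathrm{Build}(I,p,\pi,D^\circ,u,R)$ takes a cell $I=[a,b]$, prices $p\geq0$, a prior $\pi$ and a table $D^\circ$ on $I$. The integers $0\le u\le U$ and $R\ge0$ limit its branching. It returns a plan for every pair in $V_a\times V_b$ that is joined by a path.

Write $\ell=|I|$. If $\ell<\beta^2$, return for each pair a path minimizing $\langle p,\text{load}\rangle$, with nothing skipped. Otherwise proceed as follows.

**Step 1.** For every cell $J\subseteq I$ with $|J|\le\ell/\beta$, call $\mathrm{Build}(J,p,\pi,0,u,R)$, where $0$ is the all-zero table. Let $D$ record $\operatorname{cost}_p$ of the returned plans, with $\infty$ for pairs not joined by a path. This is a table on each block.

**Step 2.** For each $g\in\{0,\dots,U-u\}$ and $r\in\{1,\dots,R\}$, run a *batch* of $8\cdot2^g$ independent trials. Each trial has three parts.

**(i)** Choose $i\in\{1,2\}$ and $i'\in\{\beta-1,\beta\}$ uniformly. Independently sample $z,y,y',z'$ from $J_i,J_3,J_{\beta-2},J_{i'}$, respectively. Let $\pi'=\mathrm{Update}(I,D^\circ,\pi,y,y')$. Put $D_j=D^\circ$ for $j\in\{3,\beta-2\}$, and $D_j=D$ for all other $j$.

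**(ii)** Set $S_0=0$. For each round $l=1,\dots,T$:

- Put $\delta_l=128\|S_{l-1}\|^2S_{l-1}/\ell$.
- For every block $J_j$, call $\mathrm{Build}(J_j,p+\delta_l,\pi',D_j,u+g,R-r)$.
- Define an *$l$-chain* to be a chain whose steps each lie within a block and carry plans as follows. Within each of $J_i$ and $J_{i'}$, it has weight at most $60\omega(J_1)$ and uses plans from Step 1. It crosses any other block in one step, using the plan just returned.
- Find an $l$-chain from $z$ to $z'$ minimizing the sum, over its steps, of $\operatorname{cost}_{p+\delta_l}-\frac12\,\text{penalty}$. Discard the trial if there is none.
- Concatenate its plans. Let $X_l$ be the resulting mean, and set $S_l=S_{l-1}+X_l/T$.

**(iii)** Form the uniform mixture of these $T$ plans from $z$ to $z'$. For each pair $(v,v')\in V_a\times V_b$, extend it by $1$-chains from $v$ to $z$ and from $z'$ to $v'$ of least total $\operatorname{cost}_p$, if they exist. Note that $\delta_1=0$.

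**Step 3.** For each pair, return the plan of least $\operatorname{cost}_p$ among those produced by the trials and an arbitrary path with every arc skipped.

**Running time.** We claim that the total number of calls is at most $M=\ell^34^{U-u}2^R$. The cells in Step 1 satisfy
$$\sum_J|J|^3\le2\ell^3/\beta^2. \tag{5}$$
By induction, they contribute at most $2M/\beta^2$ calls. Step 2 contributes at most
$$\sum_{g,r}8\cdot2^g\cdot T\beta\cdot\beta^{-3}4^{-g}2^{-r}M\le3072M/\beta .$$
This proves the claim. We will start with $R=O(\log K)$, so $M=N^{O(1)}$.

Keys and optimal chains are computed by dynamic programming over vertices and the integer weight used. A plan is stored as an expression of concatenations and mixtures, together with its mean and overhead. The recursion has depth $O(\log K)$, and an update divides any prior probability by at most 3. Hence all numbers have polynomial bit length, and the total time is polynomial.

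### 4.5 Analysis

**Lemma 9.** Fix the arguments of a call and an allowance for $D^\circ$. Put
$$\mu_t=\langle p,c_t\rangle+C\log(2\ell)+\lambda(u+4\beta\Lambda_t),\qquad G^\circ=G(I,D^\circ,\pi).$$
With probability at least $1-\ell^32^{-R}$, the plan returned for $(v_a,v_b)$ satisfies
$$\operatorname{cost}_p\le\sum_{t\in I}\mu_t-2\beta\lambda G^\circ. \tag{6}$$

*Proof.* Say that a call *succeeds* if (6) holds. We use induction on $\ell$. For $\ell<\beta^2$, the cost is at most $\langle p,c(I)\rangle+\ell^3\le\langle p,c(I)\rangle+C\ell$, so (6) follows from (3).

Let $\ell\ge\beta^2$. Suppose all calls in Step 1 succeed, where the zero table has the zero allowance. Then $e_t=\mu_t-C$ is an allowance for $D$ on every block. Choose $i\in\{1,2\}$ and $i'\in\{\beta-1,\beta\}$ to minimize $G(J_i,D,\pi)$ and $G(J_{i'},D,\pi)$, respectively. Put
$$\Gamma=G(J_i,D,\pi)+G(J_{i'},D,\pi)+G(J_3,D^\circ,\pi)+G(J_{\beta-2},D^\circ,\pi),$$
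and let $g=\lceil2\beta\Gamma/\ell\rceil$.

**The case $g>U-u$.** Skipping everything costs $\lambda U\ell\le\lambda(u\ell+2\beta\Gamma)$. The cores of $I$ and of these four blocks are disjoint, so (3) gives $\Gamma+G^\circ\le\sum_{t\in I}\Lambda_t$. This proves (6).

From now on assume $g\le U-u$. Call a trial with this value of $g$ *lucky* if it chooses these $i,i'$ and all four samples are hubs of their blocks. Here $z,z'$ are judged by $D$, and $y,y'$ by $D^\circ$. By (4), each such trial is lucky with probability at least $2^{-g}/4$.

We first prove (6) assuming that some trial is lucky and all its recursive calls succeed.

**Adding the block bounds.** For $j\in\{i,i'\}$ put $B_j=e(J_j)$. This bounds the cost of the witness for $z$ or $z'$. For every other $j$ put
$$B_j=\sum_{t\in J_j}\Big(\langle p,c_t\rangle+C\log(2\ell)-C+\lambda(u+g+4\beta\Lambda'_t)\Big)-2\beta\lambda\,G(J_j,D_j,\pi').$$
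By (6) for the recursive calls, the round-$l$ plan for the reference step across such a block has
$$\operatorname{cost}_{p+\delta_l}\le B_j+\langle\delta_l,c(J_j)\rangle .$$

The priors $\pi$ and $\pi'$ agree on the first three and last three blocks. By the choice of $i$ and $i'$, the unchosen block in each end pair has $G$-value at least that of the chosen one. Hence
$$\sum_{j\ne i,i'}G(J_j,D_j,\pi')\ge\Gamma .$$
Lemma 8, together with $g\ell\le2\beta\Gamma+\ell$ and $\lambda\leq1$, now gives
$$\begin{aligned}
\sum_jB_j&\le\sum_{t\in I}\mu_t-C\ell+\lambda\big(g\ell+8\beta\ell-2\beta G^\circ-2\beta\Gamma\big)\\
&\le\sum_{t\in I}\mu_t-2\beta\lambda G^\circ-(C-8\beta-1)\ell .
\end{aligned}\tag{7}$$

**A comparison chain.** Use the witnesses in $J_i$ and $J_{i'}$, and reference steps in all other blocks. This is an $l$-chain for every $l$. Call the part between $z$ and $z'$ *inner*, and the rest *outer*.

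Charge each witness step its $D$-cost and each reference step its $B_j$. Let $E_{\rm in}$ and $E_{\rm out}$ be the total inner and outer charges. Then $E_{\rm in}+E_{\rm out}\le\sum_jB_j$.

Let $x_*$ and $\Pi_*$ be the total mean and total penalty of the inner witness steps. Put
$$\xi=x_*+c(J_{i+1}\cup\dots\cup J_{i'-1}),\qquad\varphi(x)=\|x\|^4/\ell .$$
The inner witness steps have weight at most $2^7\omega(J_1)=2^{-6}\omega(I)$. So (2) gives $\varphi(x_*)\le2^{-18}\Pi_*$. Using (1) and $\varphi(x+x')\le8\varphi(x)+8\varphi(x')$, we get
$$\varphi(\xi)\le2^{-15}\Pi_*+8\ell. \tag{8}$$

Let $\sigma_l$ and $\Pi_l$ be the total overhead and total penalty of the chain selected in round $l$. Comparing it with the inner chain gives
$$\langle p+\delta_l,X_l\rangle+\sigma_l+\tfrac12\Pi_l\le E_{\rm in}-\tfrac12\Pi_*+\langle\delta_l,\xi\rangle. \tag{9}$$

**Averaging the rounds.** Put $S=S_T$, $s=\|S\|$ and $Q=\frac1T\sum_l\|X_l\|^2$. All $X_l$ are nonnegative, so $\|S_l\|\le s$ for every $l$. We use three estimates.

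1. We have $\delta_l=32\nabla\varphi(S_{l-1})$, and the Hessian of $\varphi$ at $x$ has operator norm $12\|x\|^2/\ell$. Summing Taylor's inequality over the rounds gives
$$\frac1T\sum_l\langle\delta_l,X_l\rangle\ge\frac{32}\ell\Big(s^4-\frac{6s^2Q}T\Big).$$
2. By Cauchy–Schwarz, $\langle\delta_l,\xi\rangle\le128s^3\|\xi\|/\ell$.
3. An $l$-chain has weight at most $2\beta\omega(J_1)$, so (2) gives $\|X_l\|^4\le8\beta^2\ell\,\Pi_l$. By convexity, $\frac1{2T}\sum_l\Pi_l\ge Q^2/(16\beta^2\ell)$.

The mixture has mean $S$ and overhead $\bar\sigma\le Q+\frac1T\sum_l\sigma_l$. Averaging (9) therefore yields
$$\langle p,S\rangle+\bar\sigma\le E_{\rm in}-\tfrac12\Pi_*+\frac{32}\ell\Big(4s^3\|\xi\|+\frac{6s^2Q}T-s^4\Big)+Q-\frac{Q^2}{16\beta^2\ell}.$$
Apply the elementary inequalities
$$4s^3\|\xi\|\le\frac{s^4}2+216\|\xi\|^4,\qquad\frac{6s^2Q}T\le\frac{s^4}4+\frac{36Q^2}{T^2},\qquad Q-\frac{Q^2}{32\beta^2\ell}\le8\beta^2\ell .$$
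Since $32\cdot36/T^2=1/(32\beta^2)$, these and (8) give
$$\begin{aligned}
\langle p,S\rangle+\bar\sigma+8\varphi(S)&\le E_{\rm in}-\tfrac12\Pi_*+6912\,\varphi(\xi)+8\beta^2\ell\\
&\le E_{\rm in}+(2^{16}+8\beta^2)\ell .
\end{aligned}\tag{10}$$

**Attaching the ends.** The two chains chosen in (iii) for $(v_a,v_b)$ have total $\operatorname{cost}_p$ at most $E_{\rm out}$. Their total weight is at most $122\omega(J_1)\le2^{-6}\omega(I)$. By (2), their total mean $x_o$ and total penalty $\Pi_o$ satisfy $8\varphi(x_o)\le\Pi_o$.

The complete plan therefore has penalty $\varphi(S+x_o)\le8\varphi(S)+\Pi_o$. By (10), its cost is at most
$$E_{\rm in}+E_{\rm out}+(2^{16}+8\beta^2)\ell .$$
Since $C\ge8\beta+1+2^{16}+8\beta^2$, inequality (7) implies (6).

**Failure probability.** By (5) and induction, some call in Step 1 fails with probability at most $2\ell^32^{-R}/\beta^2$. Condition on any successful outcome of Step 1. This fixes $i,i'$ and $g$, and we may assume $g\le U-u$.

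A batch for this $g$ contains no lucky trial with probability at most $e^{-2}<1/4$. So there is no lucky trial at all with probability at most $4^{-R}$, and the first lucky trial is in batch $r$ with probability at most $4^{1-r}$.

That trial makes $T\beta$ calls, each with fresh randomness. Conditional on its arguments, each call fails with probability at most $(\ell/\beta)^32^{r-R}$. The total failure probability is therefore at most
$$4^{-R}+\ell^32^{-R}\Big(\frac2{\beta^2}+\frac{192}\beta\sum_{r\ge1}4^{1-r}2^r\Big)\le\ell^32^{-R}.\qquad∎$$

*Proof of Proposition 7.* Call Build on $[0,K]$ with $p=0$, uniform priors, the zero table, $u=0$ and $R=3\log K+2$. Take the returned plan of least cost. By Lemma 9, with probability at least $3/4$ it satisfies
$$\sigma+\|x\|^4/K\le K\big(C\log(2K)+4\beta\log K\big)\le\alpha K/4 .$$
Since $\|x\|^2\le\|x\|^4/K+K/4$, a route sampled from such a plan satisfies
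$$\mathbb E\big[\|\text{load}\|^2+\alpha\cdot(\text{number of skipped arcs})\big]=\sigma+\|x\|^2\le\alpha K/3 .$$
By Markov's inequality, the quantity in brackets is at most $\alpha K/2$ with probability at least $1/3$. In that event at most $K/2$ arcs are skipped, and the load has squared norm at most $\alpha K/2=O(K\log K)$. ∎
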